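\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}

\title[Torus knots and symplectic ellipsoids]{Optimal cobordisms between torus knots and symplectic embeddings of ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{57K10, 14B07, 53D35}
\keywords{{Cobordism distance}, {torus knots}, {plane curve singularities}, {adjacency}, {symplectic embeddings}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}

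\begin{document}

\begin{abstract}
A cobordism between two knots is \emph{optimal} if its genus is the difference of their slice genera. Gordian adjacencies of torus knots and adjacencies of plane curve singularities both give rise to such cobordisms. We decide whether an optimal cobordism exists for all pairs of torus knots outside a set of density zero. If $(a+1)(b+1)\leq(c+1)(d+1)$, there is one from $T(a,b)$ to $T(c,d)$ exactly when the interior of the ellipsoid $E(a,b)$ embeds symplectically into $E(c,d)$, and it can then be cut out by an algebraic curve. The construction applies to every algebraic knot in place of $T(a,b)$ and gives a converse to the semicontinuity of semigroups.
\end{abstract}

\maketitle

\section{Introduction}

The \emph{cobordism distance} of two knots $K_1$ and $K_2$ is the least genus of a smooth, connected, oriented surface in $S^3\times[0,1]$ that joins them. It is at least $g_s(K_2)-g_s(K_1)$, where $g_s$ is the slice genus. Kronheimer and Mrowka~\cite{KM} computed $g_s$ for \emph{algebraic knots}, the knots of irreducible plane curve singularities. For the torus knot $T(a,b)$ the answer is $\frac12(a-1)(b-1)$. This paper is about the relative version of their theorem: for which pairs of torus knots is the lower bound attained?

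\begin{definition}[\cite{Fel16}]
We write $K_1\leq_oK_2$ if there is an \emph{optimal cobordism} from $K_1$ to $K_2$, that is, one of genus $g_s(K_2)-g_s(K_1)$. We write $K_1\leq_\C K_2$ if there is an \emph{algebraic cobordism}, that is, a smooth algebraic curve in $\C^2$ that meets two spheres around the origin of radii $r_1<r_2$ transversally in $K_1$ and $K_2$, respectively.
\end{definition}

By~\cite[Corollary 1.3]{KM}, algebraic cobordisms are optimal. Both notions of adjacency compared by Feller in~\cite{Fel14} lead here. If a torus knot occurs in a minimal unknotting sequence of another (\emph{Gordian adjacency}), there is an optimal cobordism between them. If one singularity deforms to another (\emph{algebraic adjacency}), there is an algebraic cobordism between their knots.

Whenever we write $T(a,b)$, the integers $2\leq a<b$ are coprime. The \emph{semigroup} $\Gamma_K$ of an algebraic knot $K$ consists of the finite intersection multiplicities of its singularity with other germs. We set $R_K(\ell)=\#(\Gamma_K\cap[0,\ell])$. For $K=T(a,b)$ we write $\Gamma_{a,b}$ and $R_{a,b}$; this semigroup is generated by $a$ and $b$. Finally,
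\[
E(a,b)=\{(z,w)\in\C^2\;\vert\;\pi|z|^2/a+\pi|w|^2/b\leq1\}
\]
carries the standard symplectic form. We prove the following two theorems.

\begin{theorem}\label{thm:main}
Let $T(a,b)$ and $T(c,d)$ be torus knots with
\begin{equation}\label{eq:hyp}
(a+1)(b+1)\leq(c+1)(d+1).
\end{equation}
Then the following are equivalent.
\begin{enumerate}[\rm(i)]
\item $T(a,b)\leq_oT(c,d)$.
\item $T(a,b)\leq_\C T(c,d)$.
\item The interior of $E(a,b)$ embeds symplectically into $E(c,d)$.
\item $R_{a,b}(\ell)\geq R_{c,d}(\ell)$ for all $\ell$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:construction}
Let $K$ be a nontrivial algebraic knot, and let $m_1,\dots,m_r$ be the multiplicities of its singularity at the centers of the minimal embedded resolution with normal crossings. Let $T(c,d)$ be a torus knot with
\begin{equation}\label{eq:hyp2}
\sum m_i^2\leq cd\quad\text{and}\quad\sum m_i(m_i+1)\leq(c+1)(d+1).
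\end{equation}
If $R_K(\ell)\geq R_{c,d}(\ell)$ for all $\ell$, then there is an algebraic curve in $\C^2$ that has a singularity with knot $K$ at the origin and meets the unit sphere transversally in $T(c,d)$. In particular, $K\leq_\C T(c,d)$.
\end{theorem}

Condition (iv) is a finite check. An optimal cobordism requires $(a-1)(b-1)\leq(c-1)(d-1)$, so all pairs that Theorem~\ref{thm:main} leaves undecided lie in the strip
\begin{equation}\label{eq:strip}
|cd-ab|\leq(a+b)-(c+d).
\end{equation}
Among the pairs with parameters at most $M$, these make up a proportion $O(\log M/M)$. The answer for the other pairs is intricate: for instance, the Fibonacci staircase of McDuff and Schlenk~\cite{MSch} governs the smallest $n$ with $T(a,b)\leq_oT(n,n+1)$.

The inequality $R_K\geq R_{c,d}$ was found as an obstruction to Gordian adjacency by Borodzik and Livingston~\cite{BL}, to algebraic adjacency by Gorsky and N\'emethi~\cite{GN}, and to optimal cobordisms by Bodn\'ar, Celoria and Golla~\cite{BCG}. The equivalence of (iii) and (iv) is a short deduction from McDuff's proof of the Hofer conjecture~\cite{McD}. Our contribution is the existence statement, Theorem~\ref{thm:construction}, which says that under~\eqref{eq:hyp2} there is no further obstruction.

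\begin{remark}
Earlier constructions start from explicit braids or polynomials. It is elementary that $T(a,b)\leq_oT(c,d)$ if $a\leq c$ and $b\leq d$. Baader~\cite{Baa} found optimal cobordisms between the torus links with parameters $(a,kc)$ and $(c,ka)$, see also~\cite[Section 6]{Fel14}. He also showed that the cobordism distance of $T(a,b)$ and $T(c,d)$ exceeds the absolute difference of their genera by at most $a+b+c+d$. Feller~\cite{Fel16} determined the distance when $a+c\leq6$, and Feller and Park~\cite{FP} classified the pairs at distance one, up to a single pair. Feller asked in~\cite{Fel16} whether an optimal cobordism between torus knots implies an algebraic one. For quasipositive knots this fails, by Borodzik and Tru\"ol~\cite{BT}. Theorem~\ref{thm:main} answers Feller's question positively outside the strip~\eqref{eq:strip}.
\end{remark}

To prove Theorem~\ref{thm:construction}, we look for a polynomial in $y$ whose roots solve a generic perturbation of the Cauchy--Riemann equation in $x$. Borsuk's theorem provides a solution, which may have multiple components. Genericity and the semigroup inequality give one inequality for each component, and these inequalities allow us to separate the multiple roots.

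Several ideas are borrowed. That a generic almost complex structure excludes unexpected curves is the basis of symplectic packing theory~\cite{Bir,McD}. There, curves come from Seiberg--Witten theory, and McDuff and Opshtein~\cite{MO} discuss the difficulties caused by multiple components. Pseudoholomorphic curves are treated as families of polynomials, or of divisors in fibers, by Siebert and Tian~\cite{ST} and by Donaldson and Smith~\cite{DS}. The final passage to an algebraic curve follows Rudolph~\cite{Rud}. Other relations between cuspidal curves and ellipsoid embeddings appear in~\cite{Ops,MSie,Eva}.

We also show that every Gordian adjacency of torus knots forces an embedding of the corresponding ellipsoids. We do not prove Feller's conjecture~\cite{Fel14} that Gordian adjacency implies algebraic adjacency, but under~\eqref{eq:hyp} we obtain the algebraic cobordism that it predicts. Nor do we compute the cobordism distance when no optimal cobordism exists.

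Examples are collected in Section~\ref{sec:examples}. Section~\ref{sec:construction} contains the proof of Theorem~\ref{thm:construction}, and Section~\ref{sec:semigroups} deduces Theorem~\ref{thm:main}. Asymptotic consequences follow in Section~\ref{sec:asymptotics}, and we return to adjacency in Section~\ref{sec:adjacency}.

\section{Examples of optimal cobordisms}\label{sec:examples}

Let $N_{a,b}(\ell)$ be the number of pairs of integers $i,j\geq0$ with $ia+jb\leq\ell$. McDuff's theorem~\cite[Theorem 1.1]{McD}, in which necessity is due to Hutchings~\cite{Hut}, can be stated as
\begin{equation}\label{eq:mcduff}
\operatorname{int}E(a,b)\text{ embeds symplectically into }E(c,d)\iff N_{a,b}\geq N_{c,d}.
\end{equation}
With Theorem~\ref{thm:main}, it shows that nothing beyond~\eqref{eq:hyp} is needed when the braid indices are far apart.

\begin{prop}\label{prop:far}
If $4a\leq c$ and \eqref{eq:hyp} holds, then $T(a,b)\leq_\C T(c,d)$.
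\end{prop}

\begin{proof}
We have $ab\leq cd$. Otherwise $a+b>a+cd/a\geq c+d$, and~\eqref{eq:hyp} would fail. If $\theta$ is the fractional part of $\ell/b$, then
\[
\sum_{0\leq j\leq\ell/b}(\ell-jb)=\frac{\ell^2}{2b}+\frac\ell2+\frac b2\,\theta(1-\theta).
\]
Counting lattice points row by row therefore gives
\[
N_{a,b}(\ell)>\frac{\ell^2}{2ab}+\frac{\ell}{2a}\quad\text{and}\quad
N_{c,d}(\ell)\leq\frac{\ell^2}{2cd}+\frac{\ell}{2c}+\frac{d}{8c}+\frac\ell d+1.
\]
For $\ell\geq d$ we have $\frac{\ell}{2c}+\frac{d}{8c}+\frac\ell d\leq\frac{2\ell}c\leq\frac\ell{2a}$, so $N_{a,b}(\ell)>N_{c,d}(\ell)-1$. For $0\leq\ell<d$ we have $N_{c,d}(\ell)=\lfloor\ell/c\rfloor+1\leq N_{a,b}(\ell)$. Now apply~\eqref{eq:mcduff} and Theorem~\ref{thm:main}.
\end{proof}

\begin{example}
The knots $T(100,1001)$ and $T(317,318)$ satisfy~\eqref{eq:hyp}. By~\cite{MSch}, volume is the only obstruction to embedding $E(a,b)$ into a ball when $b/a\geq8\frac1{36}$. Hence $E(100,1001)$ embeds into $E(317,317)$, and the cobordism distance of the two knots is $50086-49500=586$.

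On the other hand, there is no optimal cobordism from $T(100,199)$ to $T(197,198)$, although the second knot has nearly twice the genus of the first. Condition (iv) fails at $\ell=198$.
\end{example}

\begin{example}
Some hypothesis like~\eqref{eq:hyp} is necessary in Theorem~\ref{thm:main}. We have $T(2,11)\leq_\C T(3,7)$ by~\cite[Theorem 1]{Fel16}, while $E(2,11)$ has larger volume than $E(3,7)$. The knots $T(2,7)$ and $T(3,4)$ satisfy (iv), but they have the same genus and are not concordant.
\end{example}

Our construction also reaches some pairs inside the strip~\eqref{eq:strip}.

\begin{prop}\label{prop:window}
If $\Gamma_{c,d}$ contains an integer $w\geq\max\{b,d\}$ with $aw\leq cd$, then $T(a,b)\leq_\C T(c,d)$.
\end{prop}

The choice $w=kc$ recovers Baader's cobordisms between knots, and $w=11+20$ gives $T(7,31)\leq_\C T(11,20)$. The proof is at the end of the next section.

\section{Pseudoholomorphic polynomials and proof of Theorem~\ref{thm:construction}}\label{sec:construction}

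Fix a nontrivial algebraic knot $K$ and a torus knot $T(c,d)$. The \emph{weight} of a monomial $x^iy^j$ is $ic+jd$. We also fix $q>2$. We repeatedly use the \emph{similarity principle}~\cite[Section 2.3]{MSal}: a function $\zeta$ of class $W^{1,q}_{\rm loc}$ on a domain in $\C$ with $|\bar\partial\zeta|\leq C|\zeta|$ almost everywhere is locally the product of a holomorphic function and a nowhere vanishing continuous function.

We start with the conditions to be imposed at the origin; see~\cite{Cas} for background. Let $\cO=\C\{x,y\}$, and choose an irreducible germ $\gamma\in\cO$ with knot $K$ that is not tangent to $\{x=0\}$. Let $o_1,\dots,o_r$ be the centers of its minimal embedded resolution with normal crossings, let $\cE$ be the exceptional divisor, and let $\cE_r$ be its last component. For a nonzero $h\in\cO$ we denote
\begin{itemize}
\item by $m_i(h)$ the multiplicity of its strict transform at $o_i$,
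\item by $v(h)$ the order of its pull-back along $\cE_r$, and
\item by $I(h)$ the ideal of germs whose pull-back vanishes along each component of $\cE$ to at least the same order as that of $h$.
\end{itemize}
A \emph{curvette} is a reduced germ whose strict transform is a smooth disc that meets $\cE$ only once, transversally and in a smooth point of $\cE$ on $\cE_r$. The germ $\gamma$ is a curvette, and there is one through each such point. All curvettes have multiplicity $m_i$ at $o_i$, the same tangent, and the knot $K$. By the projection formula, the intersection multiplicity of a curvette $\gamma'$ with $h$ satisfies
\begin{equation}\label{eq:projection}
(\gamma'\cdot h)_0\geq v(h),\text{ with equality if the strict transforms are disjoint.}
\end{equation}
In particular, Noether's formula gives $v(\gamma)=\sum m_i^2$.

\begin{lemma}\label{lem:local}
\begin{enumerate}[\rm(a)]
\item The codimension of $I(h)$ in $\cO$ is at most $\sum\binom{m_i(h)+1}2$.
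\item The ideal $\{v>\ell\}$ has codimension at least $R_K(\ell)$, and at least $R_K(\ell)+1$ if $\ell\geq\sum m_i^2$.
\item If $f\in I(\gamma)$ and $s$ is a curvette, then $f+\eps s$ is a curvette for all but finitely many $\eps\in\C$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Suppose a germ satisfies the conditions along the first $i-1$ exceptional curves. Divide its pull-back by the exceptional part of the pull-back of $h$ at that stage. The next condition asks the quotient to vanish to order $m_i(h)$ at $o_i$, which amounts to $\binom{m_i(h)+1}2$ linear equations.

(b) By~\eqref{eq:projection}, the ideal is contained in $\{h\;\vert\;(\gamma\cdot h)_0>\ell\}$, which has codimension $R_K(\ell)$. If $\ell\geq v(\gamma)$, then $\gamma$ lies only in the larger ideal.

(c) Let $Z$ be the exceptional part of the divisor of the pull-back of a curvette. Elements of $I(\gamma)$ define sections of $\cO(-Z)$ near $\cE$. The section given by $s$ shows that this bundle has degree $1$ on $\cE_r$ and degree $0$ on the other components. For all but finitely many $\eps$, the section given by $f+\eps s$ is nonzero at all double points of $\cE$, and every component contains such a point. Its restriction to $\cE$ then has exactly one zero, which is simple and is a smooth point of $\cE$ on $\cE_r$.
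\end{proof}

Next we perturb the complex structure. Let $\mu\colon\C\times\PP^1\to\C$ be a smooth function that vanishes unless $1<|x|<2$. Let $J_\mu$ be the almost complex structure on $\C^2$ whose $(0,1)$-vectors are spanned by $\partial_{\bar y}$ and $\partial_{\bar x}+\mu\,\partial_y$. It extends smoothly to $\PP^1\times\PP^1$. Where $y$ is finite, a map $(x,y)$ from a Riemann surface is $J_\mu$-holomorphic if and only if
\[
\bar\partial x=0\quad\text{and}\quad\bar\partial y=\mu(x,y)\,d\bar x.
\]

\begin{definition}
A \emph{$\mu$-curve} is a closed connected Riemann surface $\Sigma$ with a $J_\mu$-holomorphic map $(x,y)\colon\Sigma\to\PP^1\times\PP^1$ that is injective outside a finite set. We require that $x$ is not constant and that, near each point, $y$ is the sum of a Laurent polynomial in a local coordinate and a smooth function. If $\alpha_\xi\geq0$ and $\beta_\xi\geq0$ are the pole orders of $x$ and $y$ at $\xi\in\Sigma$, we set
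\[
\deg\Sigma=\sum_{\xi\in\Sigma}\max\{d\alpha_\xi,c\beta_\xi\}.
\]
We denote by $h_\Sigma\in\cO$ a reduced equation of the image near the origin, where it is a holomorphic curve. This is a unit if the image misses the origin.
\end{definition}

For generic $\lambda\in\C$, the number $\deg\Sigma$ is the total pole order of $y^c-\lambda x^d$ on $\Sigma$, and hence the degree of this map $\Sigma\to\PP^1$.

\begin{lemma}\label{lem:generic}
There is a function $\mu$ such that every $\mu$-curve $\Sigma$ satisfies
\[
\sum_i\binom{m_i(h_\Sigma)+1}2<N_{c,d}(\deg\Sigma).
\]
\end{lemma}

\begin{proof}
Let $Y$ be obtained from $\PP^1\times\PP^1$ by blow-ups over $(\infty,\infty)$ that resolve the indeterminacy of $y^c/x^d$ at this point. Let $X$ be the blow-up of $Y$ at $o_1,\dots,o_r$. Since $J_\mu$ is standard near all centers, it lifts to $X$. A $\mu$-curve lifts to a somewhere injective $J_\mu$-holomorphic map $u\colon\Sigma\to X$; let $B$ be its homology class.

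We claim that for generic $\mu$ all $\mu$-curves satisfy
\begin{equation}\label{eq:index}
c_1(B)+g(\Sigma)-1\geq0.
\end{equation}
The left-hand side is half the expected dimension of the moduli space in which the complex structure $j$ of $\Sigma$ varies. So it suffices to make all $\mu$-curves regular. The usual Sard--Smale argument, see \cite[Section 3.2]{MSal} and \cite[Section 4.4]{Wen}, achieves this if the linearization of the equation with respect to $(u,j,\mu)$ is surjective. This is the only point at which the special form of $J_\mu$ matters, and we check it.

The image of the linearization is closed. Let $\eta$ be a $(0,1)$-form with values in $u^*TX$ that annihilates it. Then $D_u^*\eta=0$, where $D_u$ is the linearization in $u$. Choose a small open set $U\subset\Sigma$ consisting of injective points of $u$ at which $1<|x|<2$, $y\neq\infty$ and $dx\neq0$. Variations of $j$ produce all $(0,1)$-forms supported in $U$ with values in $du(T\Sigma)$. (All variations of $j$ may be used, since those induced by diffeomorphisms contribute to the image of $D_u$.) Variations of $\mu$ produce all such forms with values in $\C\,\partial_y$. These two lines span $u^*TX$ over $U$. Hence $\eta$ vanishes on $U$, and everywhere by unique continuation. This proves~\eqref{eq:index}.

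The adjunction inequality $2g(\Sigma)-2\leq B\cdot B-c_1(B)$, see~\cite[Section 2.6]{MSal}, and~\eqref{eq:index} give $B\cdot B+c_1(B)\geq0$. If $B_0$ is the class of the curve in $Y$, this reads
\[
\sum_i\binom{m_i(h_\Sigma)+1}2<1+\frac{B_0\cdot B_0+c_1(B_0)}2.
\]
The components of $Y\setminus\C^2$ generate $H_2(Y)$, so $B_0$ is the class of a divisor $D$ supported on them. We now use the standard complex structure on $Y$. By Riemann--Roch, the right-hand side is $\chi(\cO_Y(D))$. The divisor $K_Y-D$ has negative degree on the fibers of $x$, so $h^2(D)=0$ and $\chi(\cO_Y(D))\leq h^0(D)$.

It remains to show that $h^0(D)\leq N_{c,d}(\deg\Sigma)$. Let $C_\lambda\subset Y$ be the closure of $\{y^c=\lambda x^d\}$. These curves are disjoint at infinity, so a generic one meets the image of $\Sigma$ only in $\C^2$. Hence $D\cdot C_\lambda$ is the algebraic number of zeros of $y^c-\lambda x^d$ on $\Sigma$, which is $\deg\Sigma$. A section of $\cO_Y(D)$ is a polynomial $p$ whose poles are bounded by $D$. So $p(t^c,\lambda^{1/c}t^d)$ has degree at most $\deg\Sigma$ in $t$ for generic $\lambda$. This means that all monomials of $p$ have weight at most $\deg\Sigma$.
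\end{proof}

To find $\mu$-curves, we rewrite their equation in terms of coefficients instead of roots. Let $\cP$ be the space of polynomials in $y$ of degree at most $c$. For $x\in\C$ and $0\neq p\in\cP$ set
\[
\Phi(x,p)=-\sum_{p(z)=0}\mu(x,z)\,\frac{p(y)}{y-z}\in\cP,
\]
where roots are counted with multiplicity, and set $\Phi(x,0)=0$. If $p=\prod_{i=1}^c(u_iy-w_i)$, the summands are $\mu(x,w_i/u_i)\,u_i\prod_{j\neq i}(u_jy-w_j)$. So $\Phi$ is continuous for $p\neq0$, also where the degree of $p$ drops. Since $\Phi(x,\lambda p)=\lambda\Phi(x,p)$ for $\lambda\in\C$, it is continuous everywhere.

\begin{definition}
A \emph{$\mu$-polynomial} is a map $f\colon\C\to\cP$ of class $W^{1,q}_{\rm loc}$, not identically zero and written $f(x,y)$, such that
\begin{itemize}
\item $\partial_{\bar x}f=\Phi(x,f)$, so that $f$ is holomorphic for $|x|<1$ and for $|x|>2$,
\item the germ of $f$ at the origin lies in $I(\gamma)$, and
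\item the Laurent expansion of $f$ on $|x|>2$ contains only monomials of weight at most $cd$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:existence}
If $\sum m_i(m_i+1)\leq(c+1)(d+1)$, then for every $\mu$ there is a $\mu$-polynomial.
\end{lemma}

\begin{proof}
Let $W\subset\C[x,y]$ be spanned by the monomials of weight at most $cd$. Its dimension is $\frac12(c+1)(d+1)+1$. By Lemma~\ref{lem:local}(a) there is a linear map $\iota\colon\cO/I(\gamma)\to W$ that is injective and not surjective.

Let $A=\{1\leq|x|\leq2\}$. For $\varphi\in C^0(A,\cP)$, extended by zero to $\C$, let $T\varphi$ be its Cauchy transform. Then $T\varphi$ is of class $W^{1,q}_{\rm loc}$, satisfies $\partial_{\bar x}T\varphi=\varphi$, and is $O(1/|x|)$ at infinity. Moreover, $T$ is compact as an operator on $C^0(A,\cP)$. On the Banach space $W\times C^0(A,\cP)$ consider the map
\[
\Psi(p,\varphi)=\bigl(\iota[f],\ \varphi-\Phi(\cdot,f)|_A\bigr),\quad\text{where }f=p+T\varphi
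\]
and $[f]$ is the class of the germ of $f$ in $\cO/I(\gamma)$. This map is continuous and odd, and it differs from the identity by a compact map. If it had no zero on the unit sphere, its Leray--Schauder degree on the unit ball would be odd by Borsuk's theorem~\cite[\S8]{Dei}, and its image would contain a neighborhood of $0$. This is impossible, since $\iota$ is not surjective. Hence $\Psi(p,\varphi)=0$ for some $(p,\varphi)\neq0$. The corresponding $f$ is nonzero because $\varphi=\partial_{\bar x}f$, and it is a $\mu$-polynomial.
\end{proof}

\begin{lemma}\label{lem:factor}
Let $f$ be a $\mu$-polynomial of degree $n$ in $y$. Its leading coefficient $f_n$ is a polynomial in $x$. There are a finite set $\Lambda\subset\C$ containing the zeros of $f_n$, a finite disjoint union $\Sigma=\bigsqcup\Sigma_j$ of $\mu$-curves, and a locally constant function $k\colon\Sigma\to\Z_{>0}$ with the following properties. Over $\C\setminus\Lambda$, the map $x$ is an unramified covering, $(x,y)$ is an embedding into $\C^2$, and
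\begin{equation}\label{eq:factor}
f(x_0,y)=f_n(x_0)\prod_{\xi\in\Sigma,\ x(\xi)=x_0}(y-y(\xi))^{k(\xi)}\quad\text{for }x_0\in\C\setminus\Lambda.
\end{equation}
Moreover, $\deg\Sigma_j\leq cd$ for all $j$.
\end{lemma}

We call the $\Sigma_j$ the \emph{components} of $f$. There are none if $n=0$.

\begin{proof}
Since $\Phi$ lowers the degree in $y$, the function $f_n$ is entire, and it has polynomial growth. Assume $n>0$. Let $\kappa$ be the largest number of distinct roots of $f(x,\cdot)$ at a point with $f_n(x)\neq0$. In terms of the roots $y_1,\dots,y_n$, listed with multiplicity, set
\[
\Delta=f_n^{2\kappa}\sum_{\substack{L\subset\{1,\dots,n\}\\ \#L=\kappa}}\ \prod_{\substack{i,j\in L\\ i<j}}(y_i-y_j)^2.
\]
This is a polynomial in the coefficients of $f$ that is divisible by $f_n$. In particular it is of class $W^{1,q}_{\rm loc}$ on $\C$. It is nonzero exactly where $f_n\neq0$ and there are $\kappa$ distinct roots $z_1,\dots,z_\kappa$. If $k_i$ are their multiplicities, then
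\[
\Delta=f_n^{2\kappa}\prod_i k_i\prod_{i<j}(z_i-z_j)^2.
\]
Near such a point the $k_i$ are constant, by the maximality of $\kappa$. The root $z_i$ is a simple root of $\partial_y^{k_i-1}f$, so it is of class $W^{1,q}_{\rm loc}$. The equation for $f$ becomes
\[
\sum_ik_i\bigl(\partial_{\bar x}z_i-\mu(x,z_i)\bigr)\frac f{y-z_i}=0,
\]
whence $\partial_{\bar x}z_i=\mu(x,z_i)$. As $\mu$ is Lipschitz in $y\in\C$, we get
\begin{equation}\label{eq:difference}
|\partial_{\bar x}(z_i-z_j)|\leq C|z_i-z_j|
\end{equation}
with a uniform constant. So $|\partial_{\bar x}\Delta|\leq C'|\Delta|$ where $\Delta\neq0$. The same holds almost everywhere on the zero set of $\Delta$, since the weak derivative vanishes almost everywhere there. By the similarity principle, the zeros of $\Delta$ are isolated. Since $\Delta$ is meromorphic at infinity, they form a finite set $\Lambda$.

Over $\C\setminus\Lambda$ the distinct roots form a covering space. We complete it to a closed Riemann surface $\Sigma$ with a holomorphic map $x\colon\Sigma\to\PP^1$. Let $t$ be a local coordinate at an added point. There, $y$ grows at most like a power of $1/|t|$, and $\partial_{\bar t}y$ is bounded. Subtracting a Cauchy transform shows that $y$ is the sum of a Laurent polynomial and a function of class $W^{1,q}$. Thus $y$ extends to a map into $\PP^1$ of class $W^{1,q}$, which is smooth by elliptic regularity. Then $\partial_{\bar t}y$ is smooth, and so is the second summand. Hence the connected components of $\Sigma$ are $\mu$-curves.

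For the degrees, we use Jensen's inequality
\begin{equation}\label{eq:jensen}
|f_n(x)|\prod_{i=1}^n\max\{\rho,|y_i|\}\leq\max_{|y|=\rho}|f(x,y)|.
\end{equation}
With $\rho=1$ and $x\to x_0\in\Lambda$, it shows that $\sum_{x(\xi)=x_0}k(\xi)\beta_\xi\leq\operatorname{ord}_{x_0}f_n$. With $\rho=|x|^{d/c}$ and $x\to\infty$, the right-hand side is $O(|x|^d)$, and so
\[
\deg f_n+\sum_{x(\xi)=\infty}k(\xi)\max\{\tfrac dc\alpha_\xi,\beta_\xi\}\leq d.
\]
Together these give $\sum_jk(\Sigma_j)\deg\Sigma_j\leq cd$.
\end{proof}

The next proposition removes the multiple components. It does not need $\mu$ to be generic.

\begin{prop}\label{prop:smoothing}
Assume that $m_1\leq c$ and that, for some $\mu$, there is a $\mu$-polynomial $f$ whose components satisfy $v(h_{\Sigma_j})\leq\deg\Sigma_j$. Then the conclusion of Theorem~\ref{thm:construction} holds.
\end{prop}

\begin{proof}
We keep the notation of Lemma~\ref{lem:factor} and write $\kappa\leq c$ for the number of sheets of $\Sigma$. Add $0$ to $\Lambda$, and choose a further point $x_*\in\C\setminus\Lambda$.

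\emph{Step 1: making $f$ holomorphic near $\Lambda\cup\{x_*\}$.} Nothing needs to be done at $0$. Near $x_0\in\Lambda\setminus\{0\}$, put $x=x_0+t^\nu$, with $\nu$ chosen such that the distinct roots become single-valued functions $z_1(t),\dots,z_\kappa(t)$. Each is a Laurent polynomial plus a smooth function. We multiply $z_i-z_j$ by a power of $t$ and apply~\eqref{eq:difference} and the similarity principle. This gives
\[
z_i-z_j=\lambda_{ij}t^{l_{ij}}(1+o(1))\quad\text{with }\lambda_{ij}\neq0\text{ and }l_{ij}\in\Z,\quad\text{for }i\neq j.
\]
Fix $l\geq0$ larger than all $l_{ij}$. In the expansion of $z_i$ in $t$ and $\bar t$, keep the terms of degree at most $l$ that do not involve $\bar t$, and call their sum $\hat z_i$. Then also $\hat z_i-\hat z_j=\lambda_{ij}t^{l_{ij}}(1+o(1))$. Let $\chi(|t|)\in[0,1]$ be a cut-off function that equals $1$ near $0$. If its support is small, the functions $\chi\hat z_i+(1-\chi)z_i$ are pairwise distinct for $t\neq0$. The rotation $t\mapsto e^{2\pi i/\nu}t$ permutes them as it permutes the $z_i$. So they define a new function $y$ on $\Sigma$, which is meromorphic near the points over $x_0$ and has the same pole orders as before.

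We redefine $f$ by~\eqref{eq:factor}. It is holomorphic on a punctured neighborhood of $x_0$. It is also bounded there, by~\eqref{eq:jensen} with $\rho=1$ for the old $f$, since the roots have changed by bounded amounts. So it is holomorphic at $x_0$. Near $x_*$ we use a cut-off to make the $\kappa$ distinct roots constant. From now on we use only~\eqref{eq:factor}, and no longer the differential equation.

\emph{Step 2: a family of polynomials that avoids the roots of $f$.} Choose a curvette $\gamma'$ whose strict transform is disjoint from those of all $h_{\Sigma_j}$. By Weierstrass preparation, we may take it to be a monic polynomial in $y$ with $\gamma'(0,y)=y^{m_1}$. Let $\lambda\in\C$ be generic. Near the points of $\Lambda\cup\{\infty\}$ we define holomorphic families $s$ of monic polynomials of degree $c$ by
\[
s=\begin{cases}
\gamma'(x,y)\,(y-\lambda)^{c-m_1}&\text{near }0,\\
(y-\lambda)^c&\text{near }\Lambda\setminus\{0\},\\
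y^c-\lambda x^d&\text{near }\infty.
\end{cases}
\]
Near $x_*$, select one sheet of each $\Sigma_j$. Since $\kappa\leq c$ and $\deg\Sigma_j\geq v(h_{\Sigma_j})$, Lagrange interpolation gives a holomorphic monic family $s$ of degree $c$ that takes the value
\[
(x-x_*)^{\deg\Sigma_j-v(h_{\Sigma_j})}
\]
on the selected sheet of $\Sigma_j$ and the value $1$ on all sheets that were not selected.

The function $\sigma=s(x,y)$ is now meromorphic near the points of $\Sigma_j$ over $\Lambda\cup\{x_*,\infty\}$. At these points, its poles have total order $\deg\Sigma_j$. Its zeros have total order $v(h_{\Sigma_j})$ over $0$, by~\eqref{eq:projection}, and total order $\deg\Sigma_j-v(h_{\Sigma_j})$ over $x_*$, and there are no others. So the orders add up to zero.

Remove small open discs around the points of $\Lambda\cup\{x_*,\infty\}$ from $\PP^1$, and let $\Omega\subset\C$ be the remaining compact surface. The part of $\Sigma_j$ over $\Omega$ is connected, and $\sigma$ has total winding number zero on its boundary. Hence $\sigma$ extends over it to a continuous function without zeros. Extend $s$ over $\Omega$ to any continuous family of monic polynomials of degree $c$. Then add the interpolation polynomial of degree less than $\kappa$ that takes the values $\sigma-s$ at the distinct roots of $f$. This correction vanishes over $\partial\Omega$. We have obtained a continuous monic family $s$ on $\C$ that has no root in common with $f$ over $\Omega$.

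\emph{Step 3: separating the roots.} For $x\in\Omega$, the quotient $f(x,\cdot)/s(x,\cdot)$ is a rational map of degree $c$. Its $2c-2$ critical values in $\PP^1$, counted with multiplicity, depend continuously on $x$. The preimage of $0$ consists of $\kappa$ points if $n=c$ and of $\kappa+1$ points if $n<c$. So the multiplicity of $0$ among the critical values does not depend on $x$. By compactness, the other critical values stay away from $0$. Thus, for all small $\eps\neq0$, the number $-\eps$ is a regular value for every $x\in\Omega$.

The coefficient $f_c$ of $y^c$ in $f$ is a constant, possibly zero, by the condition on weights. For small $\eps\neq0$, the family
\[
F=\frac{f+\eps s}{f_c+\eps}
\]
is therefore monic of degree $c$ and has simple roots over $\Omega$. It has the following properties.
\begin{enumerate}[(I)]
\item The discriminant of $F$ has finitely many zeros, and $F$ is holomorphic near each of them. Indeed, the discriminant is meromorphic on the removed discs and nonzero on their boundaries.
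\item The germ of $F$ at the origin is a curvette, by Lemma~\ref{lem:local}(c).
\item The roots of $F$ over a large circle form a braid with closure $T(c,d)$. Indeed, $F$ equals $y^c-\lambda'x^d$ with $\lambda'\neq0$ up to terms of smaller weight.
\end{enumerate}

\emph{Step 4: approximation.} Take small disjoint closed discs around the zeros of the discriminant, one of which is $0$, and join them by arcs into a chain $Q$. By Mergelyan's theorem, $F$ can be approximated uniformly over $Q$ by a polynomial $G\in\C[x,y]$ that is monic of degree $c$ in $y$. Applying the theorem to Taylor remainders divided by a power of $x$, we may also require that $G-F$ is divisible at $0$ by any given power of $x$. For a high power, $G$ and $F$ define the same section of $\cO(-Z)|_\cE$, in the notation of the proof of Lemma~\ref{lem:local}(c). Then the germ of $G$ is a curvette.

If the approximation is close, all members of the linear homotopy from $F$ to $G$ have simple roots over the arcs and boundary circles of $Q$. The same then holds over the boundary of a sufficiently thin smooth Jordan domain $V\supset Q$. Since $V$ contains all zeros of the discriminant of $F$, the braid of $G$ over $\partial V$ has closure $T(c,d)$.

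Let $\psi$ be a polynomial with $\psi(0)=0$ and $\psi'(0)\neq0$ that is uniformly close on the closed unit disc to a Riemann map onto $\overline V$. The curve $\{G(\psi(x),My)=0\}$ has a singularity with knot $K$ at the origin. For large $M$, its part over the closed unit disc is close to the $x$-axis, and it meets the unit sphere transversally in the closure of its braid over the unit circle. This is $T(c,d)$. Adding a small generic constant to the equation gives a smooth curve and an algebraic cobordism from $K$ to $T(c,d)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:construction}]
The smallest positive element of $\Gamma_K$ is $m_1$, so $R_K(c)\geq R_{c,d}(c)=2$ gives $m_1\leq c$. Choose $\mu$ as in Lemma~\ref{lem:generic}, and let $f$ be a $\mu$-polynomial, which exists by Lemma~\ref{lem:existence}. Let $\Sigma_j$ be a component of $f$, and put $h=h_{\Sigma_j}$ and $\ell=\deg\Sigma_j$. By Proposition~\ref{prop:smoothing}, it suffices to show that $v(h)\leq\ell$.

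We have $\ell\leq cd$ by Lemma~\ref{lem:factor}. Elements of $\Gamma_{c,d}$ below $cd$ have exactly one expression $ic+jd$ with $i,j\geq0$, and $cd$ has two. So $N_{c,d}(\ell)$ equals $R_{c,d}(\ell)$ if $\ell<cd$ and $R_{c,d}(\ell)+1$ if $\ell=cd$. Since $R_K\geq R_{c,d}$ and $\sum m_i^2\leq cd$, Lemma~\ref{lem:local}(b) gives
\[
N_{c,d}(\ell)\leq\dim\cO/\{v>\ell\}
\]
in both cases. If $v(h)>\ell$, then $I(h)\subset\{v>\ell\}$, and Lemma~\ref{lem:local}(a) yields
\[
N_{c,d}(\ell)\leq\dim\cO/I(h)\leq\sum_i\binom{m_i(h)+1}2.
\]
This contradicts the choice of $\mu$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:window}]
If $w=d$, set $h=y$. Otherwise write $w=ic+jd$ with $i,j\geq0$, so that $i+j\geq2$, and set $h=y-x-x^iy^j$. This polynomial is irreducible, because it has no monomial factor and its Newton polygon is a triangle with a primitive edge. In both cases $(x,h)$ are local coordinates at the origin, and we take $\gamma=h^a-x^b$.

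The resolution of $\gamma$ is toric in these coordinates, which shows that $v(h)=b$ and $h^a\in I(\gamma)$. The monomials of $h^a$ have weight at most $aw\leq cd$. So $h^a$ is a $\mu$-polynomial for $\mu=0$. Its only component is the normalization of $\{h=0\}$. The degree of this component is the number of roots of $h(t^c,\lambda^{1/c}t^d)$ for generic $\lambda$, which is $w\geq b$. Since $ad\leq aw\leq cd$, we have $a\leq c$, and Proposition~\ref{prop:smoothing} applies.
\end{proof}

\section{Semigroups as obstructions to optimal cobordisms}\label{sec:semigroups}

We now deduce Theorem~\ref{thm:main}. Write $\Gamma_K(0)=0<\Gamma_K(1)<\cdots$ for the elements of $\Gamma_K$. For algebraic knots $K_1$ and $K_2$, Bodn\'ar, Celoria and Golla~\cite[Theorem 1.1]{BCG} computed the Heegaard Floer invariant
\[
\nu^+(K_2\#\overline{K_1})=\max\Bigl\{0,\ g_s(K_2)-g_s(K_1)+\max_{i\geq0}\bigl(\Gamma_{K_1}(i)-\Gamma_{K_2}(i)\bigr)\Bigr\},
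\]
which is a lower bound for the cobordism distance. Consequently,
\begin{equation}\label{eq:bcg}
K_1\leq_oK_2\quad\text{implies}\quad R_{K_1}\geq R_{K_2}.
\end{equation}
In particular, under~\eqref{eq:hyp2} the three conditions $K\leq_oT(c,d)$, $K\leq_\C T(c,d)$ and $R_K\geq R_{c,d}$ are equivalent. The following lemma connects them to ellipsoids.

\begin{lemma}\label{lem:counting}
We have $N_{a,b}\geq N_{c,d}$ if and only if $ab\leq cd$ and $R_{a,b}\geq R_{c,d}$.
\end{lemma}

\begin{proof}
Each element of $\Gamma_{a,b}$ is uniquely of the form $ia+jb$ with $0\leq i<b$ and $j\geq0$. Hence
\[
N_{a,b}(\ell)=\sum_{k\geq0}R_{a,b}(\ell-kab),
\]
and likewise for $(c,d)$. Comparing term by term proves the `if' part.

Conversely, let $N_{a,b}\geq N_{c,d}$. Then $ab\leq cd$, because $N_{a,b}(\ell)\sim\ell^2/(2ab)$. For $\ell<ab$ we have $R_{a,b}(\ell)=N_{a,b}(\ell)\geq N_{c,d}(\ell)\geq R_{c,d}(\ell)$. The inequality persists for $\ell\geq ab$, since $\Gamma_{a,b}$ contains all such integers.
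\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Condition (ii) implies (i) by~\cite{KM}, and (i) implies (iv) by~\eqref{eq:bcg}. Condition (iii) implies (iv) by~\eqref{eq:mcduff} and Lemma~\ref{lem:counting}.

Assume (iv). For large $\ell$ we have $R_{a,b}(\ell)=\ell+1-\frac12(a-1)(b-1)$, so $(a-1)(b-1)\leq(c-1)(d-1)$. Adding~\eqref{eq:hyp} gives $ab\leq cd$. Now (iii) follows from Lemma~\ref{lem:counting} and~\eqref{eq:mcduff}. The multiplicities of $T(a,b)$ are given by the Euclidean algorithm and satisfy $\sum m_i^2=ab$ and $\sum m_i=a+b-1$. So~\eqref{eq:hyp2} holds, and Theorem~\ref{thm:construction} gives (ii).
\end{proof}

\section{A Fibonacci staircase for torus knots of large braid index}\label{sec:asymptotics}

We first verify that the undecided pairs are rare. Suppose that $(a-1)(b-1)\leq(c-1)(d-1)$ and that~\eqref{eq:hyp} fails. These two inequalities give~\eqref{eq:strip}. If all parameters are at most $M$, then $|cd-ab|\leq2M$. For given $a$, $b$ and $c$ this leaves at most $4M/c+1$ values of $d$. So there are $O(M^3\log M)$ such pairs, whereas the number of all pairs grows like $M^4$.

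Let $C(t)$ be the infimum of the numbers $\rho$ for which $E(1,t)$ embeds symplectically into the ball $E(\rho,\rho)$. McDuff and Schlenk~\cite{MSch} computed this function. Let $(g_0,g_1,\dots)=(1,1,2,5,13,34,\dots)$ consist of every other Fibonacci number, and let $\tau$ be the golden ratio. On $[1,\tau^4)$ the graph is the infinite staircase
\[
C(t)=\begin{cases}
t\,g_i/g_{i+1}&\text{for }(g_{i+1}/g_i)^2\leq t\leq g_{i+2}/g_i,\\
g_{i+2}/g_{i+1}&\text{for }g_{i+2}/g_i\leq t\leq(g_{i+2}/g_{i+1})^2.
\end{cases}
\]
Furthermore, $C(t)=(t+1)/3$ on $[\tau^4,7]$, and after finitely many further steps $C(t)=\sqrt t$ for $t\geq8\frac1{36}$. The whole function can be read off from smooth cobordisms.

\begin{corollary}\label{cor:staircase}
Let $n(a,b)$ be the smallest $n$ with $T(a,b)\leq_oT(n,n+1)$. Then
\[
|n(a,b)-a\,C(b/a)|\leq5\sqrt{b/a}.
\]
In particular, $n(a,b)/a\to C(t)$ if $a\to\infty$ and $b/a\to t$.
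\end{corollary}

\begin{proof}
Put $\rho=a\,C(b/a)$ and $s_\pm=\sqrt{(a\pm1)(b\pm1)}$. Comparing volumes gives $\rho\geq\sqrt{ab}\geq s_-$. Also,
\[
s_+-s_-=\frac{2(a+b)}{s_++s_-}\leq4\sqrt{b/a}.
\]
Theorem~\ref{thm:main} applies to $T(a,b)$ and $T(n,n+1)$ whenever $n\geq s_+-1$. If moreover $n>\rho$, then (iii) holds. Hence
\[
n(a,b)\leq\max\{\rho+1,s_+\}\leq\rho+4\sqrt{b/a}.
\]

Comparing genera gives $n(a,b)\geq s_-$. Let $n$ be the smallest integer with $n\geq n(a,b)$ and $n\geq s_+-1$, so that $n\leq n(a,b)+4\sqrt{b/a}$. Optimal cobordisms can be composed, and increasing both parameters of a torus knot gives one. Therefore $T(a,b)\leq_oT(n,n+1)$. By Theorem~\ref{thm:main}, the interior of $E(a,b)$ embeds into $E(n+1,n+1)$, and so $\rho\leq n+1\leq n(a,b)+5\sqrt{b/a}$.
\end{proof}

\section{Gordian and algebraic adjacency}\label{sec:adjacency}

As in~\cite{Fel14}, we write $K_1\leq_GK_2$ if $K_1$ occurs in a minimal unknotting sequence of $K_2$. The first assertion below holds for all pairs of torus knots, including those in the strip~\eqref{eq:strip}.

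\begin{corollary}\label{cor:gordian}
If $T(a,b)\leq_GT(c,d)$, then the interior of $E(a,b)$ embeds symplectically into $E(c,d)$. If in addition \eqref{eq:hyp} holds, then $T(a,b)\leq_\C T(c,d)$.
\end{corollary}

\begin{proof}
Each crossing change gives a cobordism of genus one, and unknotting number and slice genus agree on torus knots. So $T(a,b)\leq_oT(c,d)$. The second assertion now follows from Theorem~\ref{thm:main}, and~\eqref{eq:bcg} gives $R_{a,b}\geq R_{c,d}$.

By Lemma~\ref{lem:counting} and~\eqref{eq:mcduff}, it remains to show that $ab\leq cd$. We normalize Levine--Tristram signatures to be non-negative on positive torus knots. By~\cite[Section 4]{Fel14}, the adjacency implies $\sigma_\omega(T(a,b))\leq\sigma_\omega(T(c,d))$ for all roots of unity $\omega=e^{2\pi i\theta}$ of prime order. By the signature formula recalled there, $\sigma_\omega(T(a,b))$ equals $0$ for $0<\theta<\frac1{ab}$ and $2$ for $\frac1{ab}<\theta<\frac2{ab}$, and likewise for $T(c,d)$. If $ab>cd$, a value of $\theta$ slightly above $\frac1{ab}$ gives a contradiction.
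\end{proof}

For $a=2$ and $c=3$, inequality~\eqref{eq:hyp} reads $b\leq\frac43d+\frac13$. This is exactly the condition for $T(2,b)\leq_GT(3,d)$ found in~\cite{Fel14}. We do not know whether Gordian adjacency always implies~\eqref{eq:hyp}. If it does, the additional hypothesis in Corollary~\ref{cor:gordian} can be dropped.

Finally, we indicate what separates our result from an algebraic adjacency. If the family $F$ in the proof of Proposition~\ref{prop:smoothing} could be chosen to be a polynomial, then $t^{cd}F(t^{-c}x,t^{-d}y)$ would deform $y^c-\lambda'x^d$ to a singularity with knot $K$. Finding such a polynomial is an interpolation problem related to the valuative Nagata conjecture; see Tevelev~\cite{Tev} for recent progress on the latter. Our use of a non-integrable $J_\mu$ avoids this problem. We leave open whether algebraic adjacency can be added to the equivalent conditions of Theorem~\ref{thm:main}.

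\end{document}
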